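\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{con}{Conjecture [Iwaniec--Sarnak]}
\newtheorem*{claim}{Claim}
\newtheorem{thms}{Theorem}[section]
\newtheorem{lemma}[thms]{Lemma}
\newtheorem{proposition}[thms]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ad}{Ad}
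\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Optimal $L^p$-norms of Maass forms]{Optimal $L^p$-norms of Maass forms on hyperbolic $3$-manifolds and on $SL_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact congruence hyperbolic $3$-manifold. We prove that there is an exponent $p>2$ such that every $L^2$-normalized Hecke--Maass form $\phi$ on $X$ with eigenvalue $t^2$ satisfies $\|\phi\|_p\ll_\eps t^\eps$. It follows that $\|\phi\|_1\gg_\eps t^{-\eps}$. Using Gan's adjoint lifting, we prove the same bounds on the quotients of $SL_3(\R)/SO(3)$ attached to cubic division algebras over $\Q$. No form is excluded, and there is no regularity condition on the spectral parameter. All earlier bounds on these spaces lose a positive power of $t$ for each $p>2$.
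\end{abstract}
\maketitle

\section{Introduction}

An eigenfunction of large eigenvalue on a locally symmetric space is expected to spread out like a random wave, and its $L^p$-norms measure how far this is true. Quantum unique ergodicity concerns the mass of fixed open sets. An optimal $L^p$-bound with $p>2$ has to control the mass of arbitrary small sets, including sets whose structure is as fine as the wavelength. Such bounds are known on the modular surface. In this paper we prove them in dimension three and in rank two.

Let $D$ be a central division algebra of degree $n$ over a number field $F$, of one of the following two kinds.
\begin{enumerate}[label=(\alph*)]
\item $n=2$, the field $F$ has exactly one complex place, and $D$ is ramified at all real places. We put $F_\infty=\C$.
\item $n=3$ and $F=\Q$. We put $F_\infty=\R$.
\end{enumerate}
Let $\mathbf G=PGL_1(D)$ and $G=PGL_n(F_\infty)$, and let $K$ be a maximal compact subgroup of $G$. Fix a compact open subgroup $K_f$ of $\mathbf G(\mathbb A_f)$. Let $U=K_f$ in case (b), and let $U$ be the product of $K_f$ and the compact groups at the real places in case (a). Set
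\[
Y=\mathbf G(F)\backslash\mathbf G(\mathbb A)/U,\qquad X=Y/K,\qquad d=\dim X.
\]
In case (a), $X$ is a finite union of compact hyperbolic $3$-orbifolds, and every compact arithmetic hyperbolic $3$-manifold is commensurable with one of these. In case (b), $X$ is a finite union of compact quotients of $SL_3(\R)/SO(3)$, and $d=5$.

Fix a finite set $S$ of places outside which $D$ is split and $K_f$ has the factor $PGL_n(\mathcal O_\fp)$. For $\fp\notin S$ of norm $q$, let $T_\fp$ be $q^{-(n-1)/2}$ times the Hecke operator of the double coset of $\mathrm{diag}(\varpi_\fp,1,\dots,1)$. A \emph{Hecke eigenfunction} is a smooth function on $Y$ of $L^2$-norm one which is an eigenfunction of all these $T_\fp$. A \emph{Hecke--Maass form} is a $K$-invariant Hecke eigenfunction $\phi$ with $\Delta\phi+t^2\phi=0$. We always assume $t\ge2$.

For surfaces we have the following \cite{IS}, \cite{Sa}.

\begin{con}
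On a compact subset of an arithmetic hyperbolic surface, Hecke--Maass forms satisfy $\|\phi\|_p\ll_\eps t^\eps$ for $2<p\le\infty$.
\end{con}

On the modular surface, Humphries and Khan \cite{HK} obtained $\|\phi\|_4\ll t^{3/152+\eps}$, and Ki \cite{Ki} proved the conjecture for $p\le4$. An asymptotic formula for the fourth moment is given in \cite{P1}. For power savings on compact surfaces, see \cite{HH}.

In dimension three the range of $p$ must be restricted. Rudnick and Sarnak \cite{RS} found forms with $\|\phi\|_\infty\gg t^{1/2}$, and for these the bound fails when $p>6$. To our knowledge, it has been an open problem, in both cases (a) and (b), whether the bound holds for any $p>2$. Sogge \cite{So} proved on every compact manifold that
\[
\|\phi\|_p\ll t^{\frac{d-1}2\left(\frac12-\frac1p\right)}\qquad\left(2\le p\le\tfrac{2(d+1)}{d-1}\right),
\]
and Blair and Sogge \cite{BS} gained a power of $\log t$ in nonpositive curvature. In higher rank, Marshall \cite{Ma} found the local bounds for joint eigenfunctions with regular spectral parameter. These also lose a power of $t$. In case (a), Hou \cite{Hou} saved a power over Sogge's bound by amplification, and Gao, Wu and Xi \cite{GWX} improved the saving. The most recent result is the following \cite{P2}, where Sogge's exponent would be $\frac15$.

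\begin{thma}
In case {\rm(a)}, $\|\phi\|_{10/3}\ll_\eps t^{\frac9{50}+\eps}$.
\end{thma}

Our main theorem removes the power of $t$ when $p$ is close to $2$.

\begin{thm}\label{t:main}
Let $X$ be as in {\rm(a)} or {\rm(b)}. There is $p_0=p_0(X)>2$ such that every Hecke--Maass form $\phi$ on $X$ satisfies
\[
\|\phi\|_p\ll_\eps t^\eps\qquad(2\le p\le p_0)
\]
for every $\eps>0$.
\end{thm}

\begin{rem}
1. We assume neither the Ramanujan conjecture nor the Lindel\"of hypothesis, and we need no lower bound for the eigenvalues of $T_\fp$. In case (b), the spectral parameter may lie on a wall of the Weyl chamber.

2. Case (a) rests on published results only. Case (b) also uses Gan's adjoint lifting from $GL_3$ to $GL_8$ \cite{Gan}, which we state as Theorem \ref{t:ad}(2). That work relies on the stable twisted trace formula, and so it carries the usual proviso about the twisted weighted fundamental lemma. We use it only in Lemma \ref{l:ad}.

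3. The number $p_0-2$ is small and we have not computed it. We do not determine the largest admissible $p$, and we do not treat noncompact quotients.
\end{rem}

The general lower bound for the $L^1$-norm is $t^{-(d-1)/4}$ \cite{SZ}. Theorem \ref{t:main} gives the optimal exponent.

\begin{cor}\label{c:l1}
For $X$ and $\phi$ as in Theorem \ref{t:main}, we have $\|\phi\|_1\gg_\eps t^{-\eps}$.
\end{cor}

Theorem \ref{t:main} follows from two non-concentration theorems on $Y$. Let $\fg=\fk\oplus\fs$ be the Cartan decomposition, with the inner product given by the Killing form and the Cartan involution. Elements of $\fg$ act on functions by right differentiation. Let $\Delta_\fs$ and $\Delta_\fk$ be the sums of the squares of orthonormal bases of $\fs$ and $\fk$. The Casimir operator $\cC=\Delta_\fs-\Delta_\fk$ equals $\Delta$ on $K$-invariant functions. We call a Hecke eigenfunction $\psi$ \emph{microlocalized} if, for some $\xi\in\fs$,
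\begin{equation}\label{e:micro}
\cC\psi=-t^2\psi,\qquad\|(W-i\langle\xi,W\rangle)\psi\|_2\le t^{15/16}|W|\quad(W\in\fg).
\end{equation}
For $0<r\le\delta$, let $d_{r,\delta}$ be the left-invariant Riemannian distance on $G$ for which $Z+W\in\fs\oplus\fk$ has squared length $|Z|^2/r^2+|W|^2/\delta^2$. It descends to $Y$. We write $E[r,\delta]$ for the open $1$-neighbourhood of $E\subset Y$ in this distance. Thus $E[\delta,\delta]$ is the ordinary $\delta$-neighbourhood.

The first theorem treats scales much larger than the wavelength.

\begin{thm}\label{t:coarse}
There is $c_1>0$, and for each $0<\eta<1$ there is $c>0$, with the following property. Let $\eps>0$ and $t^{-c_1}\le\delta\le t^{-\eps}$. If $\psi$ is microlocalized and $\vol E[\delta,\delta]\le\delta^\eta$, then
\[
\int_E|\psi|^2\ll_{\eta,\eps}\delta^c.
\]
\end{thm}

The second theorem reduces finer sets to these scales.

\begin{thm}\label{t:fine}
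For each $0<\eta<1$ and each integer $J\ge7$ there is $c>0$ with the following property. Let $\delta$ be sufficiently small and let $\vol E[\delta^J,\delta]\le\delta^\eta$. Then there is $E'\subset E$ such that $\vol E'[\delta^6,\delta]\le\delta^{\eta/2}$ and
\[
\int_{E\setminus E'}|\psi|^2\ll_{\eta,J}\delta^c
\]
for every Hecke eigenfunction $\psi$.
\end{thm}

Both proofs study an average of Hecke operators restricted to a small set. The Rankin--Selberg bound shows that its norm is at most about $1$. The relevant eigenvalue of $\psi$ also has size $1$, so any power saving suffices.

In Theorem \ref{t:coarse} the saving comes from the oscillation of $\psi$. We detect it by the flattening method of Bourgain and Gamburd \cite{BG}, as developed in \cite{BY}, \cite{BdS} and \cite{BISG}. This is analogous to the improvements of the pressure bound for resonances in \cite{Na} and \cite{BD}. Our count of Hecke returns follows the ideas of Bourgain and Lindenstrauss \cite{BL} and of Silberman and Venkatesh \cite{SV}.

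In Theorem \ref{t:fine} we apply the large sieve to a high power, in the manner of Linnik and of Duke and Kowalski \cite{DK}. It shows that the Hecke average is small except near a few Casimir eigenvalues. An estimate of Du and Zhang \cite{DZ} then shows that none of these eigenvalues contributes much on a sparse set.

\section{Preliminaries}

Implied constants may depend on $D$, $K_f$, $S$ and $\eps$. The letter $c$ denotes a positive constant which may change from line to line. Sets are assumed measurable, and $t$ is assumed large.

Put $\Lambda=\mathbf G(F)$ and $\cV=\mathbf G(\mathbb A_f)/K_f$, so that $Y=\Lambda\backslash(G\times\cV)$. Let $y_1,y_2,\dots$ represent the finitely many $\Lambda$-orbits on $\cV$. Their stabilizers are cocompact lattices in $G$. It follows that, for each compact $\Omega\subset G$,
\begin{equation}\label{e:stab}
\#\{\gamma\in\Lambda\cap\Omega:\gamma y=y\}\ll_\Omega1\qquad\text{uniformly in }y\in\cV.
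\end{equation}

Set
\[
T'_\fp=T_\fp^*T_\fp-d_\fp,\qquad d_\fp=1+q^{-1}+\dots+q^{1-n}.
\]
This is $q^{1-n}$ times the operator of the double coset of $\mathrm{diag}(\varpi_\fp,\varpi_\fp^{-1})$ if $n=2$, and of $\mathrm{diag}(\varpi_\fp,1,\varpi_\fp^{-1})$ if $n=3$. The operator $B_\fp=T_\fp+T_\fp^*+T'_\fp$ is given by a nonnegative, symmetric, $\Lambda$-invariant kernel on $\cV$. Its entries are $O(q^{-1/2})$. Each row has $O(q^4)$ nonzero entries and has sum $O(q^2)$. Its norm on $\ell^2(\cV)$ is $O(1)$, because the regular representation is tempered.

There are finitely many extensions of $F$ of degree $n$ which are unramified at the primes outside $S$. Let $F'/F$ be a finite Galois extension containing them all. For large $P$, the Chebotarev theorem gives a set $\cP$ of primes of $F$ whose norms are \emph{distinct rational primes} in $[P,2P]$, with $\gg P/\log P$ members in each Frobenius class of $F'/F$. Choose weights
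\[
0<\omega(\fp)\ll P^{-1}\log P,\qquad\sum_{\fp\in\cP}\omega(\fp)=1,
\]
which give each class exactly its Chebotarev density. Define
\[
B=\sum_{\fp\in\cP}\omega(\fp)B_\fp,
\]
and let $b_l(y,y')$ be the kernel of $B^l$. On $L^2(Y)$ we have $\|B\|\ll P^2$. The next lemma is a form of the amplifier of \cite{IS}.

\begin{lemma}\label{l:amp}
For each Hecke eigenfunction $\psi$ there is a self-adjoint Hecke operator $A$, with kernel bounded in modulus by $b_1$, such that $A\psi=\psi$. In particular, $|\psi|\le B|\psi|$.
\end{lemma}

\begin{proof}
Let $T_\fp\psi=\lambda\psi$. Since $T_\fp$ is normal, $T_\fp^*$ and $T'_\fp$ act on $\psi$ by $\bar\lambda$ and $|\lambda|^2-d_\fp$. We have $2|\lambda|+\bigl||\lambda|^2-d_\fp\bigr|\ge1$. Hence some $aT_\fp+\bar aT_\fp^*+a'T'_\fp$, with $|a|\le1$ and $a'\in[-1,1]$, fixes $\psi$. Average these operators with the weights $\omega(\fp)$.
\end{proof}

Only finitely many one-dimensional automorphic representations occur in $L^2(Y)$. Since $n$ is prime, every other one corresponds by Jacquet--Langlands \cite{BR} to a cuspidal representation $\pi$ of $GL_n$. This $\pi$ has trivial central character and bounded level, and it is unramified outside $S$. The operator $B$ acts on it by
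\begin{equation}\label{e:b}
b(\pi)=\sum_{\fp\in\cP}\omega(\fp)\left(2\re\lambda_\pi(\fp)+|\lambda_\pi(\fp)|^2-d_\fp\right),
\end{equation}
and $-\cC$ acts by a real number $\kappa(\pi)$.

Let $\cF(Q)$ be the set of those $\pi$ which meet the spectral subspace $-\Delta_\fs-\Delta_\fk\le Q^2$. On this subspace, elliptic regularity gives
\begin{equation}\label{e:ell}
\|\nabla^ju\|_2\ll_jQ^j\|u\|_2.
\end{equation}
So each $\pi\in\cF(Q)$ has infinitesimal character $O(Q)$ and analytic conductor $Q^{O(1)}$.

\begin{proposition}\label{p:arith}
$(1)$ For $\pi\in\cF(Q)$, we have $\sum_{\fp\in\cP}|\lambda_\pi(\fp)|^2\ll P(PQ)^\eps$.

$(2)$ For a unitary cuspidal representation $\sigma$ of $GL_m$, $m\le8$, which is unramified at $\fp$, we have $|\lambda_\sigma(\fp)|\le8q^{\frac12-\frac1{65}}$.

$(3)$ Let $\sigma$ run over the cuspidal representations of $GL_m$, $m\le8$, which are unramified outside $S$ and have central character of finite order and analytic conductor at most $Q^C$. There is $C'=C'(C)$ such that, for coefficients $a_\fm$ supported on ideals prime to $S$,
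\[
\sum_\sigma\Bigl|\sum_{\mathrm N\fm\le x}a_\fm\lambda_\sigma(\fm)\Bigr|^2\ll(Qx)^\eps(x+Q^{C'})\sum_\fm|a_\fm|^2.
\]
\end{proposition}

For (1), see \cite{Br} and \cite{Li}. For (2), see \cite{LRS}. For (3), see \cite{TZ}.

We call $\pi$ \emph{monomial} if it is automorphically induced from a character of an extension of degree $n$.

\begin{thms}\label{t:ad}
$(1)$ {\rm(Gelbart--Jacquet \cite{GJ})} A cuspidal representation $\pi$ of $GL_2$ has an adjoint lift $\Ad\pi$ to $GL_3$, compatible at all places. The lift is cuspidal unless $\pi$ is monomial.

$(2)$ {\rm(Gan \cite[Theorems 1.2, 1.3, 1.5]{Gan})} Let $\pi$ be a unitary cuspidal representation of $GL_3$ with a discrete series component at a finite place. There is an isobaric sum $\Ad\pi$ of unitary cuspidal representations, of total degree $8$, which is the adjoint lift of $\pi$ at almost all places. If $\pi$ is not monomial, then one of the following holds:
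\begin{enumerate}[label={\rm(\roman*)}]
\item $\Ad\pi$ is cuspidal and self-dual;
\item $\pi$ is a twist of a self-dual representation, and $\Ad\pi$ has type $3+5$;
\item a quadratic base change of $\pi$ is induced from four different cubic fields.
\end{enumerate}
At every unramified prime, the Satake parameters of $\pi$ have modulus $q^a$ with $|a|\le\frac14-\frac1{130}$.
\end{thms}

In case (b) the local hypothesis of (2) holds for all $\pi\in\cF(Q)$, since $D$ ramifies at a finite place.

We turn to analysis. Let $\delta$ be small and $r\le\delta$. For fixed $a$, the $d_{r,\delta}$-ball of radius $a$ about $1$ contains all $\exp(Z)k$ with $Z\in\fs$, $k\in K$, $|Z|<ar/2$ and $\mathrm{dist}(k,1)<a\delta/2$. Conversely, its elements have this form with $|Z|\ll r$, as one sees by projecting to $G/K$, and with $\mathrm{dist}(k,1)\ll\delta$. So the ball has volume $\asymp r^d\delta^{\dim K}$.

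Let $\vartheta(\exp(Z)k)$ be a product of Lipschitz cutoffs in $|Z|/r$ and $\mathrm{dist}(k,1)/\delta$, supported in the unit ball, with $\|\vartheta\|_{L^2(G)}=1$. For $f\in L^2(Y)$, define
\[
f^\sharp(x)=\Bigl(\int_G|f(xg)|^2\vartheta(g)^2dg\Bigr)^{1/2}.
\]

\begin{lemma}\label{l:sharp}
Let $\|f\|_2=1$.

$(1)$ We have $\|f^\sharp\|_2=1$ and $\|f\|_{L^2(E)}\le\|f^\sharp\|_{L^2(E[r,\delta])}$. If $f$ vanishes off $E$, then $f^\sharp$ vanishes off $E[r,\delta]$.

$(2)$ For unit vectors $Z\in\fs$ and $W\in\fk$, we have $\|Zf^\sharp\|_2\ll1/r$ and $\|Wf^\sharp\|_2\ll1/\delta$.

$(3)$ We have $(B|f|)^\sharp\le Bf^\sharp$ and $\langle B|f|,|f|\rangle\le\langle Bf^\sharp,f^\sharp\rangle$.
\end{lemma}

\begin{proof}
Part (1) is Fubini's theorem. The triangle inequality in $L^2(G)$ gives
\[
\|f^\sharp(\cdot\,h)-f^\sharp\|_2\le\|\vartheta(h^{-1}\cdot)-\vartheta\|_2.
\]
This implies (2), because left translation by $K$ does not change $|Z|$. Since $B$ is positive and commutes with right translations, (3) follows from the Minkowski and Cauchy--Schwarz inequalities.
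\end{proof}

We quote three more results. For a subgroup $H$ of $G$, let $H^{(\rho)}$ be its $\rho$-neighbourhood in the ordinary left-invariant metric. Let $\beta_\rho$ be the $L^1$-normalized indicator of the ball of radius $\rho$ about $1$.

\begin{thms}[{\cite[Lemma 4.1]{BISG}, after \cite{BdS}}]\label{t:flat}
For $\alpha,\alpha'>0$ there is $\zeta>0$ such that the following holds for every compact $\Omega\subset G$ and all sufficiently small $\rho_0$. Let $\mu$ be a symmetric probability measure on $\Omega$ with $\|\mu*\beta_{\rho_0}\|_2\ge\rho_0^{-\alpha'}$. Suppose that $(\mu*\mu)(H^{(\rho)})\le\rho_0^{-\zeta}\rho^\alpha$ for all $\rho\ge\rho_0$ and all proper closed connected subgroups $H$. Then
\[
\|\mu*\mu*\beta_{\rho_0}\|_2\le\rho_0^\zeta\|\mu*\beta_{\rho_0}\|_2.
\]
\end{thms}

\begin{thms}[{\cite[Theorem 2]{BP}}]\label{t:sph}
A positive definite spherical function $\varphi$ on $G$ with Laplace eigenvalue $\nu^2$ satisfies $\varphi(\exp Z)\ll(1+\nu|Z|)^{-1/2}$ for $Z\in\fs$, $|Z|\le1$.
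\end{thms}

Put $c_0=\frac d{3(d+1)(d+2)}$.

\begin{thms}[Du--Zhang]\label{t:dz}
Let $E\subset\R^d$ be a union of lattice unit cubes in a ball of radius $O(R)$, with $O(sR^{d/2})$ of them in each cube of side $R^{1/2}$. If $\hat f$ is supported in the unit ball, then
\[
\int_0^R\|e^{i\tau\Delta}f\|_{L^2(E)}^2d\tau\ll R^{1+\eps}s^{6c_0}\|f\|_2^2.
\]
\end{thms}

This is \cite[Theorem 1.6]{DZ} for the set $E\times[0,R]$, with $\alpha=d+1$, $\gamma\ll1$ and dyadic values $\lambda\ll sR^{(d+1)/2}$ in the notation there.

We say that $E\subset Y$ is \emph{$(s,R,Q)$-sparse} if, for every $x\in Y$, the set
\[
E_x=\{Z\in\fs:|Z|\le R,\ x\exp(Z/Q)\in E\}
\]
occupies a proportion $O(s)$ of each ball of radius $R^{1/2}$ in $\fs$.

\begin{lemma}\label{l:sparse}
Let $1\le R\le Q^{1/2}$ and $R^{-1}\le s\le1$, and let $\lambda$ be real with $|\lambda|\le Q^2/2$. Suppose that a smooth function $u$ on $Y$ satisfies
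\[
\|\nabla^ju\|_2\ll Q^j\quad(j=0,1,2),\qquad\|(\Delta_\fs+\lambda)u\|_2\ll Q^2/R.
\]
If $E$ is $(s,R,Q)$-sparse, then $\|u\|_{L^2(E)}\ll R^\eps s^{c_0}$.
\end{lemma}

\begin{proof}
Let $\mathcal L=\Delta+\lambda/Q^2$, with the Euclidean Laplacian of $\fs$. We first show that
\begin{equation}\label{e:euc}
\|f\|_{L^2(E_x)}\ll R^\eps s^{c_0}\left(\|f\|_2+R\|\mathcal Lf\|_2\right)\qquad(f\in H^2(\fs)).
\end{equation}
The part of $f$ with frequency greater than $1$ has norm at most $2\|\mathcal Lf\|_2$. So we may assume that $\hat f$ is supported in the unit ball.

Apply Theorem \ref{t:dz}, with $s^{1/2}$ in place of $s$, to the unit cubes in which $E_x$ has measure at least $s^{1/2}$. On the other cubes $I$, use the Plancherel--P\'olya inequality $\sum_I\sup_I|e^{i\tau\Delta}f|^2\ll\|f\|_2^2$. This gives
\[
\int_0^R\|e^{i\tau\mathcal L}f\|^2_{L^2(E_x)}d\tau\ll R^{1+\eps}s^{3c_0}\|f\|_2^2.
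\]
We have $\|e^{i\tau\mathcal L}f-f\|_2\le\tau\|\mathcal Lf\|_2$. Averaging over $0\le\tau\le Rs^{c_0}$, we obtain \eqref{e:euc}.

Now take $f_x(Z)=\chi(Z/R)u(x\exp(Z/Q))$, where $\chi\in C_c^\infty(\fs)$ equals $1$ on the unit ball. In the left-invariant frame, the differential of $\exp$ at $Z/Q$ is $1+O(R/Q)$. Hence
\[
|\mathcal Lf_x|\ll\frac{|(\Delta_\fs+\lambda)u|}{Q^2}+\frac{R|\nabla^2u|}{Q^3}+\frac{|\nabla u|}{RQ}+\frac{|u|}{R^2},
\]
where the right side is evaluated at $x\exp(Z/Q)$. For each $Z$, its $L^2$-norm in $x$ is $O(1/R)$. Square \eqref{e:euc}, integrate over $x\in Y$, and divide by $R^d$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

In this section we assume Theorems \ref{t:coarse} and \ref{t:fine}. The first two lemmas give a quantitative form of the microlocal lift; compare \cite{Ze}.

\begin{lemma}\label{l:lift}
There are functions $\Phi_\xi$ on $Y$, $\xi\in\fs$, with $\int\|\Phi_\xi\|_2^2d\xi=1$ and the following properties.

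$(1)$ For every Lipschitz function $w$ on $Y$,
\[
\int_Yw|\phi|^2=\int_\fs\int_Yw|\Phi_\xi|^2\,d\xi+O\left(t^{-7/8}\|\nabla w\|_\infty\right).
\]

$(2)$ The function $\Phi_\xi/\|\Phi_\xi\|_2$ is microlocalized, except for a set of $\xi$ which has measure $O(t^{-1/8})$ with respect to $\|\Phi_\xi\|_2^2d\xi$.
\end{lemma}

\begin{proof}
Choose a smooth real $\chi$ on $\fs$, supported in $|Z|\le t^{-7/8}$, with $\|\chi\|_2=1$ and $\|\nabla\chi\|_2\ll t^{7/8}$. Set
\[
\Phi_\xi(x)=(2\pi)^{-d/2}\int_\fs\phi(x\exp Z)\chi(Z)e^{-i\langle\xi,Z\rangle}dZ.
\]
This is an integral of right translates of $\phi$, so it has the same Hecke and Casimir eigenvalues. By Plancherel's theorem,
\[
\int|\Phi_\xi(x)|^2d\xi=\int|\phi(x\exp Z)|^2\chi(Z)^2dZ,
\]
which gives (1).

Let $W\in\fg$ be a unit vector, with component $W_\fs$ in $\fs$. Since $\phi$ is $K$-invariant, the $W$-derivative of $\phi(x\exp Z)$ in $x$ and its $W_\fs$-derivative in $Z$ both equal $W_\fs\phi+O(|Z||\nabla\phi|)$, evaluated at $x\exp Z$. Integration by parts in $Z$ and Plancherel's theorem give
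\[
\int\|(W-i\langle\xi,W\rangle)\Phi_\xi\|_2^2d\xi\ll t^{-7/4}\|\nabla\phi\|_2^2+\|\nabla\chi\|_2^2\ll t^{7/4}.
\]
Sum over an orthonormal basis of $\fg$ and apply Chebyshev's inequality to get (2).
\end{proof}

\begin{lemma}\label{l:inv}
Let $\psi$ satisfy \eqref{e:micro}. Then $|\xi|\asymp t$. If $Z_0=\xi/|\xi|$, then every real Lipschitz function $w$ on $Y$ satisfies
\[
\int_Y(Z_0w)|\psi|^2\ll t^{-1/16}\|\nabla w\|_\infty.
\]
\end{lemma}

\begin{proof}
Write $\cC=\sum\eps_jW_j^2$, with $\eps_j=1$ on $\fs$ and $\eps_j=-1$ on $\fk$. The identity $t^2=\sum\eps_j\|W_j\psi\|_2^2$ and \eqref{e:micro} give $|\xi|=t+O(t^{15/16})$. The number $\langle\cC\psi,w\psi\rangle$ is real, so integration by parts gives
\[
\mathrm{Im}\sum_j\eps_j\int_Y(W_jw)(W_j\psi)\bar\psi=0.
\]
Replace $W_j\psi$ by $i\langle\xi,W_j\rangle\psi$, using \eqref{e:micro}, and divide by $|\xi|$.
\end{proof}

Let $\cA_r$ be the self-adjoint operator on $L^2(X)$ which averages over balls of radius $r$ in $G/K$.

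\begin{proposition}\label{p:lp}
There is $c>0$, independent of $\eps$, such that
\[
\left\|(\cA_r-\cA_{2r})|\phi|^2\right\|_1\ll r^c\qquad(t^{-3/4}\le r\le t^{-\eps}).
\]
\end{proposition}

\begin{proof}
Let $w=(\cA_r-\cA_{2r})w_0$, where $w_0$ is a real function on $X$ with $|w_0|\le1$. Then $|w|\le2$ and $\|\nabla w\|_\infty\ll1/r$. By duality and Lemma \ref{l:lift}, it is enough to show that $\int w|\psi|^2\ll r^c$ for every microlocalized $\psi$.

Fix an integer $J\ge17+6/c_1$. Put
\[
\delta=r^{1/(J-1)},\qquad\tau_0=r\delta^{-1/2},\qquad\tilde w(x)=\frac1{\tau_0}\int_0^{\tau_0}w(x\exp\tau Z_0)\,d\tau.
\]
Lemma \ref{l:inv}, applied to the translates of $w$, gives
\begin{equation}\label{e:flow}
\int(w-\tilde w)|\psi|^2\ll\delta^{-1/2}t^{-1/16}\le t^{-1/32}.
\end{equation}

Expand $w_0$ in an orthonormal basis of joint eigenfunctions $u_i$ of the invariant differential operators on $X$. Let $\nu_i^2$ be the Laplace eigenvalue of $u_i$, and $\varphi_i$ its spherical function. The operator $\cA_r-\cA_{2r}$ acts on $u_i$ by a scalar which is $O(\min(1,r\nu_i))$. Also $\langle u_i(\cdot\,g),u_j\rangle=\varphi_i(g)\langle u_i,u_j\rangle$. By Theorem \ref{t:sph},
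\begin{equation}\label{e:xray}
\|\tilde w\|_2^2\ll\sup_{\nu\ge0}\frac{\min(1,r\nu)^2}{(1+\tau_0\nu)^{1/2}}\ll\delta^{1/4}.
\end{equation}

The derivatives of $\tilde w$ along $\fs$ are $O(1/r)$. For a unit vector $W\in\fk$, the $\fs$-component of $\Ad(\exp(-\tau Z_0))W$ is $O(\tau)$. So the derivatives of $\tilde w$ along $\fk$ are $O(\delta^{-1/2})$. As $\delta^J=r\delta$, the function $\tilde w$ varies by $O(\delta^{1/2})$ on a unit ball for $d_{\delta^J,\delta}$. Let $E=\{|\tilde w|>\delta^{1/16}\}$. By \eqref{e:xray},
\[
\vol E[\delta^J,\delta]\ll\delta^{1/8}.
\]
Let $E'$ be given by Theorem \ref{t:fine} with $\eta=\frac19$. Then $\vol E'[\delta^6,\delta^6]\le\delta^{1/18}$, and $t^{-c_1}\le\delta^6\le t^{-\eps/J}$. So Theorem \ref{t:coarse} applies to $E'$ at the scale $\delta^6$, with $\eta=\frac1{108}$. We obtain $\int_E|\psi|^2\ll\delta^c$, with $c$ independent of $\eps$. Thus $\int|\tilde w||\psi|^2\ll\delta^{1/16}+\delta^c$. Together with \eqref{e:flow}, this proves the proposition.
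\end{proof}

The function in Proposition \ref{p:lp} is $O(r^{-d})$ pointwise. Hence its $L^{p_1}$-norm is $O(1)$ for $p_1=1+c/d$. Put $r_0=t^{-3/4}$. We sum over $r=2^jr_0\le t^{-\eps/d}$, and use the pointwise bound for the last average. This gives
\begin{equation}\label{e:smooth}
\left\|\cA_{r_0}|\phi|^2\right\|_{p_1}\ll t^\eps.
\end{equation}

We have $\|\phi\|_\infty\le t^{d/2}$ by the local bound \cite{So}. For $1\le V\le t^{d/2}$, set
\[
s=V^{-1/d},\qquad E=\{|\phi|>V\},\qquad E'=\{x\in E:\cA_{Cr_0}1_E(x)\ge s\},
\]
where $C$ is a large constant. On the $r_0$-neighbourhood $E^+$ of $E'$ we have $\cA_{(C+1)r_0}1_E\gg s$. So $\vol E^+\ll V^{-2}/s\le V^{-1}$. By \eqref{e:smooth} and H\"older's inequality,
\[
\int_{E'}|\phi|^2\le\int_{E^+}\cA_{r_0}|\phi|^2\ll t^\eps V^{-(1-1/p_1)}.
\]
Next, take $Q=2t$ and $R=t^{1/2}$. The map $Z\mapsto x\exp(Z/Q)K$ sends a ball of radius $R^{1/2}$ in $|Z|\ll R$ to a set of diameter $O(r_0)$, with Jacobian $\asymp Q^{-d}$. If this set contains a point of $E\setminus E'$, then it lies in the ball of radius $Cr_0$ about that point, where $E$ has density less than $s$. Thus $E\setminus E'$ is $(s,R,Q)$-sparse. Lemma \ref{l:sparse}, with $\lambda=t^2$, gives $\int_{E\setminus E'}|\phi|^2\ll t^\eps s^{2c_0}$.

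Define $p_0=2+\min(1-1/p_1,\,2c_0/d)$. We have shown that
\[
\int_{|\phi|>V}|\phi|^2\ll t^\eps V^{2-p_0}.
\]
Summation over dyadic $V$ proves Theorem \ref{t:main}.

For Corollary \ref{c:l1}, let $E=\{|\phi|^2\ge(2\vol X)^{-1}\}$. Then
\[
\tfrac12\le\int_E|\phi|^2\le(\vol E)^{1-2/p_0}\|\phi\|_{p_0}^2,
\]
and so $\|\phi\|_1\gg\vol E\gg t^{-\eps}$.

\section{Proof of Theorem \ref{t:coarse}}

We begin with the bound that uses no oscillation.

\begin{lemma}\label{l:rs}
If $P\le1/\delta$ and $\vol E[\delta,\delta]\ll P^{-2}$, then $\|1_EB1_E\|\ll\delta^{-\eps}$.
\end{lemma}

\begin{proof}
Let $f$ vanish off $E$, with $\|f\|_2=1$, and form $f^\sharp$ with $r=\delta$. By Lemma \ref{l:sharp}, $|\langle Bf,f\rangle|\le\langle Bf^\sharp,f^\sharp\rangle$. The projection of $f^\sharp$ to the one-dimensional representations has squared norm $\ll\|f^\sharp\|_1^2\ll P^{-2}$. Its projection to $-\Delta_\fs-\Delta_\fk>\delta^{-4}$ has squared norm $O(\delta^2)$. Both contribute $O(1)$, since $\|B\|\ll P^2$. The rest lies in representations $\pi\in\cF(\delta^{-2})$. For these, $b(\pi)\ll\delta^{-\eps}$ by Proposition \ref{p:arith}(1).
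\end{proof}

The next lemma shows that Hecke paths rarely end near a subgroup.

\begin{lemma}\label{l:ret}
For each compact $\Omega\subset G$ there is $C_0\ge1$ with the following property. Let $l\ge0$ and $\rho\le P^{-C_0l}$. For all $y\in\cV$, all $j$, all $g\in G$ and all proper closed connected subgroups $H$,
\[
\sum_{\gamma\in\Lambda\cap\Omega\cap gH^{(\rho)}}b_l(y,\gamma y_j)\ll_{l,\Omega}P^{-l/3}.
\]
\end{lemma}

\begin{proof}
The case $l=0$ follows from \eqref{e:stab}, so let $l\ge1$. Let $\mathcal Z$ be the range of summation, and set
\[
\Sigma=\{\alpha\in\mathcal Z^{-1}\mathcal Z:b_{2l}(y_j,\alpha y_j)>0\}.
\]
By \eqref{e:stab}, the map $\gamma\mapsto\gamma^{-1}y$ has bounded fibres on $\mathcal Z$. Hence the square of our sum is
\begin{equation}\label{e:sq}
\sum_{\gamma,\gamma'\in\mathcal Z}b_l(y_j,\gamma^{-1}y)\,b_l(\gamma^{-1}y,\gamma^{-1}\gamma'y_j)\ll\sum_{\alpha\in\Sigma}b_{2l}(y_j,\alpha y_j).
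\end{equation}
The set $\Sigma$ is symmetric and bounded, and it lies within $O(\rho)$ of $H$. Let $\Lambda_0$ be the group it generates. Let $\mathcal R$ be the real span of $\Ad\Lambda_0$ in $\End_{F_\infty}(\fg)$.

We show that $\mathcal R\ne\End_{F_\infty}(\fg)$ if $C_0$ is large. Otherwise, $\End_{F_\infty}(\fg)$ has a real basis made of products of at most $(\dim G)^2$ elements of $\Ad\Sigma$. Write these as matrices in a fixed $F$-basis of the trace zero elements of $D$. The entries lie in $F$, have denominators at most $P^{O(l)}$, and are bounded at every archimedean place. So the determinant of the real basis is a nonzero element of a fixed number field, with bounded conjugates and denominator at most $P^{O(l)}$. Its modulus is therefore at least $P^{-O(l)}$.

Replace each element of $\Sigma$ by a nearby element of $H$. This changes the determinant by $O(\rho)$. The new determinant is zero, because either $H$ is trivial or $\Ad H$ preserves the proper nonzero subspace $\mathrm{Lie}\,H$. For large $C_0$ this is a contradiction.

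\begin{claim}
Fix $\fp_1,\dots,\fp_{2l}\in\cP$. There are $O_l(1)$ elements $\alpha\in\Sigma$ for which the kernel of $B_{\fp_1}\cdots B_{\fp_{2l}}$ is nonzero at $(y_j,\alpha y_j)$.
\end{claim}

\begin{proof}[Proof of Claim]
Call $\alpha\in\Lambda$ \emph{integral} if the eigenvalues of $\Ad\alpha$ are algebraic integers. The integral elements in a bounded subset of $G$ have only finitely many characteristic polynomials, and all elements of $\Lambda$ are semisimple. So some neighbourhood of $1$ in $G$ contains no other integral element. Hence a subset of $\Sigma$ has $O(1)$ elements if all its quotients $\alpha^{-1}\alpha'$ are integral.

Suppose first that $\Lambda_0$ is Zariski dense in $\mathbf G$. By Burnside's theorem, $F_\infty\mathcal R=\End_{F_\infty}(\fg)$, so we are in case (a). The intersection $\mathcal R\cap i\mathcal R$ is a proper ideal of $\End_\C(\fg)$, and so it is zero. Thus $\mathcal R$ is a real form of $\End_\C(\fg)$. All traces of $\Ad\Lambda_0$ therefore lie in the proper subfield $F_0=F\cap\R$.

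These traces are integral at the primes outside $\cP$, where $\Lambda_0$ lies in a compact group. A prime $\fp\in\cP$ is unramified and of degree one over $\Q$, so there is a second prime of $F$ above $\fp\cap F_0$. That prime is not in $\cP$, because it lies above the same rational prime as $\fp$. So the traces are integral at $\fp$ too. This applies to all powers of an element. Hence every element of $\Lambda_0$ is integral, and $\#\Sigma\ll1$.

Suppose now that the identity component $\mathbf H$ of the Zariski closure of $\Lambda_0$ is a proper subgroup. The preimage of $\Lambda_0\cap\mathbf H$ in $D^\times$ spans a subalgebra of $D$. As $n$ is prime, this subalgebra is $F$, a field $L$ of degree $n$, or $D$.

If it is $D$, then $\mathbf H$ is irreducible. This forces $n=3$ and $\mathbf H$ to be a form of $SO_3$. The corresponding adjoint involution is determined by $\mathbf H$, so it is an anti-automorphism of $D$ over $F$. This is impossible, since $D$ has order $3$ in the Brauer group. If the subalgebra is $F$, then $\Lambda_0$ is finite, and its elements are integral.

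In the remaining case $\Lambda_0$ normalizes $L$, so it meets at most $n$ cosets of $L^\times/F^\times$. Take $\alpha,\alpha'$ as in the Claim and in the same coset, and represent $\alpha^{-1}\alpha'$ by $a\in L^\times$. The eigenvalues of $\Ad a$ are the ratios of conjugates of $a$ over $F$. They are units away from the $\fp_i$, and they have valuations $O(l)$ above the $\fp_i$. So there are $O_l(1)$ possibilities for the ideal of $L$ generated by $a^n/N_{L/F}(a)$. For fixed $\alpha$, two choices of $\alpha'$ with the same ideal have an integral quotient. The Claim follows.
\end{proof}

Suppose that exactly $m$ primes occur just once among $\fp_1,\dots,\fp_{2l}$. The kernel of $B_{\fp_1}\cdots B_{\fp_{2l}}$ factors over the distinct primes. A prime occurring once gives a factor $O(P^{-1/2})$. A repeated prime gives a factor $O_l(1)$, by the bound for $B_\fp$ on $\ell^2(\cV)$. The total $\omega$-weight of such tuples is $\ll_l(P^{-1}\log P)^{(2l-m)/2}$. By the Claim, \eqref{e:sq} is $\ll_l(P^{-1}\log P)^l\ll_lP^{-2l/3}$.
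\end{proof}

We now use the oscillation of $\psi$.

\begin{lemma}\label{l:gap}
For each $\alpha>0$ there is $c_2>0$ with the following property. Let $\Omega\subset G$ be compact, and let $\sigma$ be a complex measure on $\Omega$ such that
\[
|\sigma|(gH^{(\rho)})\ll\rho^\alpha\qquad(t^{-2}\le\rho\le1)
\]
for all $g\in G$ and all proper closed connected subgroups $H$. Let $f$ be smooth and supported in $\Omega$. Suppose that $\|f\|_2\ll1$ and $\|(W-i\langle\xi,W\rangle)f\|_2\ll t^{15/16}|W|$ for all $W\in\fg$, where $|\xi|\asymp t$. Then
\[
\|\sigma*f\|_2\ll t^{-c_2}.
\]
\end{lemma}

\begin{proof}
Write $L_g$ and $R_g$ for left and right translation on $L^2(G)$. Expanding the squares and using the unimodularity of $G$, we find that
\begin{equation}\label{e:lr}
\int_G|\langle L_gf,f\rangle|^2dg=\int_G|\langle R_gf,f\rangle|^2dg.
\end{equation}
Both integrands are supported in a fixed compact set. We have
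\[
\langle R_g(\Ad(g^{-1})W)f,f\rangle=\langle WR_gf,f\rangle=-\langle R_gf,Wf\rangle.
\]
By the hypothesis on $f$, it follows that
\[
|\Ad^*(g)Z_0-Z_0|\,|\langle R_gf,f\rangle|\ll t^{-1/16},\qquad Z_0=\xi/|\xi|.
\]
Since $\fg$ is simple, the differential of $g\mapsto\Ad^*(g)Z_0$ vanishes nowhere. By compactness in $(g,Z_0)$, the bounded $g$ with $|\Ad^*(g)Z_0-Z_0|\le v$ form a set of measure $O(v)$. Hence both sides of \eqref{e:lr} are $O(t^{-1/16})$.

Take $\zeta$ from Theorem \ref{t:flat} with $\alpha'=\frac1{200}$, and put $\rho_0=t^{-2}$. The total mass of $|\sigma|$ is $O(1)$. We may assume that it is at least $t^{-\zeta}$, since otherwise there is nothing to prove. Let $\nu$ be the probability measure proportional to $|\sigma|$, and let $\check\nu$ be its image under inversion. Set $\mu_j=(\check\nu*\nu)^{*2^j}$.

Each $\mu_j$ is an average of left translates of $\nu$. So $\mu_j(H^{(\rho)})\le\rho_0^{-\zeta}\rho^\alpha$ for $\rho\ge\rho_0$. We have $\|\mu_0*\beta_{\rho_0}\|_2\ll\rho_0^{-\dim G/2}$. Repeated use of Theorem \ref{t:flat} therefore gives some $j\le1+\zeta^{-1}\dim G$ with
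\[
\|\mu_j*\beta_{\rho_0}\|_2\le t^{1/100}.
\]
Let $\mathcal S$ be convolution by $\sigma$. By the spectral theorem and Jensen's inequality,
\[
\|\mathcal Sf\|_2^{2^{j+1}}\ll\langle(\mathcal S^*\mathcal S)^{2^j}f,f\rangle\ll\int|\langle L_gf,f\rangle|\,d\mu_j(g).
\]
Since $\|\nabla f\|_2\ll t$, we may replace $\mu_j$ by $\mu_j*\beta_{\rho_0}$ with an error $O(1/t)$. By the Cauchy--Schwarz inequality, the integral is then $O(t^{\frac1{100}-\frac1{32}})$. This proves the lemma.
\end{proof}

Let $E$ and $\psi$ be as in Theorem \ref{t:coarse}, and put $P=\delta^{-\eta/10}$. Let $E_1$ be the union of $E$ and all its neighbours under $B$, and let $E_2=E_1[\delta,\delta]$. Each point has $O(P^5)$ neighbours, and Hecke correspondences commute with right translations. So
\[
\vol E_2[\delta,\delta]\ll P^5\delta^\eta=P^{-5}.
\]
Choose a smooth $\chi$ with $1_{E_1}\le\chi\le1$, supported in $E_2$, such that $\nabla^j\chi\ll_j\delta^{-j}$. With $A$ from Lemma \ref{l:amp}, set
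\[
M=\chi A\chi,\qquad M_+=1_{E_2}B1_{E_2}.
\]
Let $N$ be the least integer with $P^N\ge t^2$. Then $P^N\le t^3$ and $N\ll_{\eta,\eps}1$. We have $M\psi=\psi$ on $E$. Since $M$ is self-adjoint,
\begin{equation}\label{e:jensen}
\|\psi\|_{L^2(E)}^N\le\|M\psi\|_2^N\le\|M^N\psi\|_2.
\end{equation}

Choose $\theta_j\in C_c^\infty(G)$ whose left translates under the stabilizer of $y_j$ sum to $1$. Let $\Omega$ be a closed ball with smooth boundary containing all their supports. Put $\psi_j(g)=\theta_j(g)\psi(g,y_j)$. By \eqref{e:micro} and Lemma \ref{l:inv}, the functions $\psi_j$ satisfy the hypotheses on $f$ in Lemma \ref{l:gap}.

For fixed $g$, the operators $M^N$ and $M_+^l$ act on $\cV$ by kernels, which we call $m(g;y,y')$ and $m^+_l(g;y,y')$. For $g\in\Omega$,
\[
(M^N\psi)(g,y_i)=\sum_j\sum_{\gamma\in\Lambda\cap\Omega\Omega^{-1}}m(g;y_i,\gamma y_j)\,\psi_j(\gamma^{-1}g).
\]
Replace the variable $g$ in the kernel by $h\in\Omega$, take the supremum over $h$, and use the Sobolev embedding $W^{\dim G,1}(\Omega)\subset L^\infty(\Omega)$. By Minkowski's inequality,
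\begin{equation}\label{e:sob}
\|M^N\psi\|_2\ll\sum_{i,j,\partial}\int_\Omega\|\sigma_h*\psi_j\|_2\,dh.
\end{equation}
Here $\partial$ runs over the derivatives of order at most $\dim G$. The measure $\sigma_h$ depends on $i,j,\partial$, and gives mass $\partial m(h;y_i,\gamma y_j)$ to each $\gamma\in\Lambda\cap\Omega\Omega^{-1}$.

The derivatives fall only on the factors $\chi$. Dropping the cutoffs in the last $l$ steps, we have, for $0\le l\le N$,
\[
|\partial m(h;y_i,y')|\ll_N\delta^{-\dim G}\sum_ym^+_{N-l}(h;y_i,y)\,b_l(y,y').
\]
Let $C_0$ be the constant of Lemma \ref{l:ret} for $\Omega\Omega^{-1}$. Given $t^{-2}\le\rho\le1$, apply that lemma with $l=\lfloor\log(1/\rho)/(C_0\log P)\rfloor\le N$. We get
\[
|\sigma_h|(gH^{(\rho)})\ll_N\delta^{-1-\dim G}\,\Theta(h)\,\rho^{1/(3C_0)},\qquad\Theta(h)=\sum_i\sum_{l=0}^N(M_+^l1)(h,y_i).
\]
Let $c_2$ be given by Lemma \ref{l:gap} for $\alpha=1/(3C_0)$. It does not depend on $\eta$ or $\eps$. Then \eqref{e:sob} yields
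\[
\|M^N\psi\|_2\ll_Nt^{-c_2}\delta^{-1-\dim G}\int_\Omega\Theta(h)\,dh\ll_Nt^{-c_2}\delta^{-1-\dim G}(1+\|M_+\|)^N.
\]
We have $\delta^{-N}\le t^{30/\eta}$. So Lemma \ref{l:rs}, with the exponent $c_2\eta/120$, gives $(1+\|M_+\|)^N\ll t^{c_2/4}$. Choose $c_1=c_2/(4+4\dim G)$. Then
\[
\|M^N\psi\|_2\ll t^{-c_2/2}\le P^{-Nc_2/6}.
\]
By \eqref{e:jensen}, Theorem \ref{t:coarse} holds with $c=c_2\eta/30$.

\section{Proof of Theorem \ref{t:fine}}

For an isobaric representation $\Pi$ with gamma factor $\prod_j\Gamma_\R(s+\mu_j)$, put
\[
z(\Pi)=\re\sum_j\mu_j^2.
\]
The first lemma says that one summand of $\Ad\pi$ nearly determines $\kappa(\pi)$, apart from certain Artin representations.

\begin{lemma}\label{l:ad}
There is a constant $\kappa_0$ with the following property. Let $\pi\in\cF(Q)$ and $\Pi=\Ad\pi$.

$(1)$ $\Pi$ is unramified outside $S$ and has analytic conductor $Q^{O(1)}$. Also
\[
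\lambda_\Pi(\fp)=|\lambda_\pi(\fp)|^2-1\quad(\fp\notin S),\qquad\kappa(\pi)=\kappa_0z(\Pi)+O(Q).
\]

$(2)$ Either $\kappa(\pi)=O(1)$, or $\Pi=\Pi_0\boxplus\Pi_1$ with the following description. The part $\Pi_0$ is absent or corresponds to $\Ind_L^F1-1$, where $L/F$ has degree $n$ and $L\subset F'$. Each cuspidal summand $\sigma$ of $\Pi_1$ has central character of finite order, and
\[
z(\Pi)=mz(\sigma)+O(Q)\qquad\text{for some }m\in\{1,\tfrac65,2,6\}.
\]
\end{lemma}

\begin{proof}
(1) Up to an additive constant, $\kappa(\pi)$ is a fixed multiple of the sum of the squares of the roots, evaluated on the infinitesimal character of $\pi$. So the formula for $\kappa(\pi)$ holds if the $\mu_j$ agree up to $O(1)$ with those of the local adjoint $L$-factors of $\pi$. In case (a), everything now follows from Theorem \ref{t:ad}(1).

In case (b), we compare the functional equations of $L(s,\pi\times\tilde\pi)/\zeta(s)$ and $L(s,\Pi)$. Let $\gamma_v(s)$ be the quotient of their local gamma factors at $v$. Then $\gamma_v=1$ for almost all $v$, and $\prod_v\gamma_v=1$. For a prime $\ell$, the divisor of $\gamma_\ell$ has period $2\pi i/\log\ell$, and these periods are pairwise incommensurable. The divisor of $\gamma_\infty$ lies in a horizontal strip. Hence no $\gamma_v$ has a zero or a pole.

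For $\ell\notin S$, both local $L$-factors have all their poles in $\re s<\frac12$. For the first factor, this follows from the last assertion of Theorem \ref{t:ad}(2). For the second, it holds because the summands of $\Pi$ are unitary and cuspidal. So the poles are exactly the zeros of the respective gamma factors, and the two $L$-factors agree. They have degree $8$, so $\Pi_\ell$ is unramified.

At infinity, both $L$-factors have their poles in $\re s<1$, so neither gamma factor has a pole in $\re s\le0$. Comparing the zeros there, we see that the two lists of $\mu_j$ agree up to shifts by $0$ or $\pm2$. Then $\gamma_\infty$ is a rational function without zeros or poles, so it is constant.

For $\ell\in S$, the function $\gamma_\ell$ is a constant times $\ell^{a_\ell s}$, where $|a_\ell|$ is the difference of the two conductor exponents up to $O(1)$. The product formula forces $a_\ell=0$. So $\Pi$ has bounded level.

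(2) Suppose that $\pi$ is monomial, with Weil group parameter $\varrho=\Ind_L^F\chi$. Then $L$ is unramified outside $S$, and $\Ad\varrho=(\Ind_L^F1-1)\oplus\varrho_1$. If $\varrho$ has finite projective image, then $\kappa(\pi)=O(1)$.

Otherwise, the identity component of the Zariski closure of this image is a nontrivial diagonal torus, stable under an $n$-cycle. It is therefore the whole diagonal torus of $PGL_n$. In particular, $L$ is unique up to conjugacy. The weights of $\varrho_1$ are the roots, which are distinct. They form one Galois orbit, or two opposite orbits when $L$ is cyclic cubic. So $\varrho_1$ is irreducible and self-dual, or it is the sum of two mutually dual irreducible representations of trivial determinant. These constituents are induced from characters of solvable Galois extensions. They are automorphic \cite{AC}, and they give the summands of $\Pi_1$. The assertion holds with $m=1$ or $m=2$.

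Suppose that $\pi$ is not monomial. If $\Pi$ is cuspidal, take $m=1$. In case (iii) of Theorem \ref{t:ad}(2), the uniqueness of $L$ just proved shows that the base change has finite projective image. So $\kappa(\pi)=O(1)$. In case (ii), the summands are the normalized symmetric square and symmetric fourth power of a form on $GL_2$, and $\pi$ is a twist of the first \cite{Ra}, \cite{Kim}. Their infinitesimal characters have the forms $\{0,\pm\nu\}$ and $\{0,\pm\nu,\pm2\nu\}$. This gives $m=6$ and $m=\frac65$.
\end{proof}

\begin{lemma}\label{l:few}
For $\theta,\eps>0$ there is $c>0$ with the following property. If $Q^\theta\le P\le Q$, then the set
\[
\{\kappa(\pi):\pi\in\cF(Q),\ |b(\pi)|>Q^{-c}\}
\]
is covered by $O_{\theta,\eps}(Q^\eps)$ intervals of length $Q$.
\end{lemma}

\begin{proof}
We take $c\le\theta/100$ and assume that $Q$ is large. Put $\beta(\sigma)=\sum_{\fp\in\cP}\omega(\fp)\lambda_\sigma(\fp)$. We may discard those $\pi$ with $\kappa(\pi)=O(1)$. The character of $\Ind_L^F1-1$ has mean zero, so $\beta(\Pi_0)=0$ by our choice of weights. By \eqref{e:b} and Lemma \ref{l:ad},
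\[
b(\pi)=2\re\beta(\pi)+\beta(\Pi_1)+O(P^{-1}).
\]
Thus, if $|b(\pi)|>Q^{-c}$, then
\begin{equation}\label{e:bias}
|\beta(\sigma)|\ge Q^{-c}/20
\end{equation}
for $\sigma=\pi$ or for a cuspidal summand $\sigma$ of $\Pi_1$. By Lemma \ref{l:ad}, this $\sigma$ confines $\kappa(\pi)$ to $O(1)$ intervals of length $Q$. It also belongs to the family in Proposition \ref{p:arith}(3), for a fixed $C$. It remains to count the members of that family which satisfy \eqref{e:bias}.

Let $k=\lceil C'/\theta\rceil$ and $x_\fp=\omega(\fp)\lambda_\sigma(\fp)$. By Proposition \ref{p:arith}(2), we have $\sum|x_\fp|^j\ll_jP^{-j/70}$ for $j\ge2$. By \eqref{e:bias}, this is $o(|\beta(\sigma)|^j)$. Newton's identities show that the $k$-th elementary symmetric function of the $x_\fp$ is $(1+o(1))\beta(\sigma)^k/k!$.

This symmetric function is $\sum_\fm a_\fm\lambda_\sigma(\fm)$, where $\fm$ runs over products of $k$ distinct primes of $\cP$ and $a_\fm=\prod_{\fp\mid\fm}\omega(\fp)$. We have $\sum a_\fm^2\ll_k(P^{-1}\log P)^k$. Apply Proposition \ref{p:arith}(3) with $x=(2P)^k\ge Q^{C'}$. The number of $\sigma$ satisfying \eqref{e:bias} is $\ll Q^{2kc+\eps/2}$. So it suffices to take $c\le\eps/(4k)$.
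\end{proof}

Put $s=\delta^{\eta/(2J)}$. The next lemma makes a set coarser by one factor of $\delta$.

\begin{lemma}\label{l:step}
Let $r=\delta^j$ with $7\le j\le J$, and let $r'=r/\delta$. Every $E\subset Y$ has a subset $E'$ such that
\[
\vol E'[r',\delta]\ll s^{-1}\vol E[r,\delta],\qquad\|\psi\|_{L^2(E\setminus E')}\ll\delta^c
\]
for every Hecke eigenfunction $\psi$. Here $c=c(\eta,J)>0$.
\end{lemma}

\begin{proof}
Let $C$ be a large constant. Let $E'$ be the set of $x\in E$ such that $E[r,\delta]$ occupies a proportion at least $s$ of the $d_{r',\delta}$-ball of radius $C$ about $x$. The volume bound follows from the Vitali covering lemma. Set
\[
E''=(E\setminus E')[r,\delta],\qquad Q=\frac1{r\delta},\qquad R=\delta^{-4}.
\]
Then $R\le Q^{1/2}$, $R^{1/2}/Q=r'$ and $s\ge1/R$.

We check that $E''$ is $(s,R,Q)$-sparse. Let $x\in Y$, and let $\mathcal B\subset\fs$ be a ball of radius $r'$ within $O(R/Q)$ of the origin. Suppose that $x\exp\mathcal B$ meets $E''$. Then $x\exp\mathcal B$ lies within $d_{r',\delta}$-distance $O(1)$ of a point $x_0\in E\setminus E'$. Take a maximal $5r$-separated set of points $Z\in\mathcal B$ with $x\exp Z\in E''$. Each such $x\exp Z$ lies in a unit $d_{r,\delta}$-ball centred in $E$. These balls are disjoint, as one sees by lifting to $G$ and projecting to $G/K$. They lie in $E[r,\delta]$ and in the $d_{r',\delta}$-ball of radius $C$ about $x_0$. So their number is $O(s(r'/r)^d)$, which proves sparseness.

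Take $P=s^{-c_0/4}$. Then $Q^\theta\le P\le Q$ for some $\theta=\theta(\eta,J)>0$, and $P^2\le\delta^{-1/2}$. By Lemmas \ref{l:amp} and \ref{l:sharp}, we have $\psi^\sharp\le B\psi^\sharp$, and so
\begin{equation}\label{e:dom}
\|\psi\|_{L^2(E\setminus E')}\le\|\psi^\sharp\|_{L^2(E'')}\le\|B\psi^\sharp\|_{L^2(E'')}.
\end{equation}
The operators $\Delta_\fs$ and $\Delta_\fk$ commute with each other and preserve every automorphic representation. Let $f$ be the projection of $\psi^\sharp$ to their joint spectral subspace
\[
-\Delta_\fs\le Q^2/4,\qquad-\Delta_\fk\le\delta^{-4}.
\]
By Lemma \ref{l:sharp}(2), $\|\psi^\sharp-f\|_2\ll\delta$. Every infinite-dimensional representation which occurs in $f$ belongs to $\cF(Q)$.

Apply Lemma \ref{l:few} with a small $\eps$, and add one interval about $0$ for the one-dimensional representations. We obtain
\[
Bf=u_0+\sum_{1\le i\ll Q^\eps}u_i,\qquad\|u_0\|_2\le Q^{-c},\qquad\|u_i\|_2\ll P^2.
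\]
For $i\ge1$, the function $u_i$ lies in the same spectral subspace as $f$. Its spectrum for $-\cC$ lies within $Q$ of a number $\lambda_i$ with $|\lambda_i|\le Q^2/2$. Hence
\[
\|(\Delta_\fs+\lambda_i)u_i\|_2\le\|(\cC+\lambda_i)u_i\|_2+\|\Delta_\fk u_i\|_2\ll(Q+\delta^{-4})P^2\ll P^2Q^2/R.
\]
By this and \eqref{e:ell}, Lemma \ref{l:sparse} applies to $P^{-2}u_i$. So the right side of \eqref{e:dom} is
\[
\ll P^2\delta+Q^{-c}+Q^{2\eps}P^2s^{c_0}\le\delta^{1/2}+Q^{-c}+Q^{2\eps}s^{c_0/2}.
\]
Since $Q\le\delta^{-J-1}$, this is at most a positive power of $\delta$ when $\eps$ is small in terms of $\eta$ and $J$.
\end{proof}

Apply Lemma \ref{l:step} successively for $j=J,J-1,\dots,7$. The final set $E'\subset E$ satisfies
\[
\vol E'[\delta^6,\delta]\ll_Js^{6-J}\delta^\eta=s^6\delta^{\eta/2}.
\]
So $\vol E'[\delta^6,\delta]\le\delta^{\eta/2}$ for small $\delta$. The mass of $\psi$ on the discarded sets is $O(\delta^c)$. This proves Theorem \ref{t:fine}, and with it Theorem \ref{t:main}.

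\end{document}
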